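# Smoothness and classification of pure multi-bubble wave maps in all equivariance classes $k\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the forward global $k$-equivariant wave maps $\mathbb R^{1+2}\to\mathbb S^2$ that carry no radiation, for every $k\ge2$ and every number $J$ of bubbles. Only finite energy is assumed. These solutions are $C^\infty$, their signs alternate, their scales obey universal laws, and they are parametrized by their $J$ scales at one late time. In particular, the threshold two-bubble is unique and smooth for every $k\ge2$, and infinite-time towers of any height exist for $k=2$.

## 1. Results

Fix $k\ge2$ and consider
$$u_{tt}-\Delta u+r^{-2}f(u)=0,\qquad f(u)=\tfrac{k^2}2\sin 2u,\qquad \Delta=\partial_r^2+r^{-1}\partial_r. \tag{1.1}$$
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2(r\,dr)$. Set $|g|_1=|g_r|+|g|/r$, $\|g\|_H=\||g|_1\|$, $\mathcal H=H\times L^2$ and $\mathcal L_0=-\Delta+k^2r^{-2}$. The conserved energy is $\mathcal E$, and $Q=2\arctan r^k$ is the harmonic map. For signs $\iota_j$ and scales $\lambda_1>\dots>\lambda_J$, put
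$$\mathcal Q(\lambda)=\sum_{j=1}^J\iota_jQ(r/\lambda_j),\qquad \nu_j=\lambda_j/\lambda_{j-1},\qquad \nu_1=\nu_{J+1}=0 .$$
A **pure $J$-bubble** is a finite energy solution on some $[T_0,\infty)$ such that, for some continuous $\lambda(t)$ and $g=u-\mathcal Q(\lambda)$,
$$D(t):=\|g\|_H+\|u_t\|+\sum_j\nu_j^{k/2}\longrightarrow0\qquad(t\to\infty).$$
By soliton resolution [JL4], these are, modulo $\pi$, all nonconstant forward global solutions without radiation. For $J=1$ they are static, so we take $J\ge2$.

### Previous results

* Jendrej [J] constructed a pure two-bubble; the proof applies to all $k\ge2$. None exists for $k=1$ (Rodriguez [R]).
* Jendrej and Lawrie [JL1] proved the following for $k\ge2$. A solution in $\mathcal H$ with energy $2\mathcal E(Q)$ is global. Either it scatters in both time directions, or it scatters in one and is a pure two-bubble in the other.
* The main theorem of Jendrej and Lawrie [JL2] gives, for $k\ge4$, a two-bubble with $H^2$ regularity and an asymptotic expansion. They used it to prove uniqueness for $k\ge4$ [JL3]. Higher regularity and $k=2,3$ are discussed in [JL2] but not treated.
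* Hwang and Kim [HK] constructed a pure $J$-bubble with $H^2$ regularity for each $k\ge3$ and each $J$. They note that $k=2$ with arbitrary $J$ seems to require further ideas.

Finite-time towers are constructed in [JK, KP]. Signs and rates have been classified for the parabolic analogue of (1.1) in [KM, JeK].

### New results

Let $\gamma=\frac{4k^2}{\pi}\sin\frac\pi k$. For $k\ge3$ let
$$\alpha_j=\Big(\frac k{k-2}\Big)^{j-1}-1,\qquad c_1=1,\qquad \gamma c_j^{k-2}=\alpha_j(\alpha_j+1)c_{j-1}^k .$$
For $k=2$ let $\alpha_j=\sqrt\gamma=4/\sqrt\pi$ for $j\ge2$.

Fix $Z\in C_c^\infty(0,\infty)$ with $\int ZQ'\,dr=1$, and let $z_j(g)=\int g\,Z(r/\lambda_j)\frac{dr}r$. We always choose the scales so that $z_j(g)=0$ for all $j$. This changes them only by factors $1+o(1)$.

**Theorem 1 (regularity and rigidity).** *Let $k\ge2$, $J\ge2$, and let $u$ be any pure $J$-bubble.*

(a) *The function $r^{-k}u$ is a $C^\infty$ radial function on $(T_0,\infty)\times\mathbb R^{2k+2}$. In particular the map into $\mathbb S^2$ is smooth.*

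(b) *The signs alternate, and $\lambda_1$ has a limit in $(0,\infty)$. Normalize $u$ by sign and scaling so that $\iota_1=1$ and $\lambda_1\to1$. If $k\ge3$, then $\lambda_j\sim c_jt^{-\alpha_j}$. If $k=2$, then*
$$\log\frac1{\nu_2}\sim\frac{4t}{\sqrt\pi},\qquad \log\frac1{\nu_j}\sim\frac1{\nu_{j-1}}\quad(3\le j\le J).$$

(c) *For large $t$, $\|\mathcal L_0g\|+\|g_t\|_H\lesssim t^{-3/2}$.*

To parametrize these solutions, define $x(t,\lambda)\in\mathbb R^J$ by $x_1=\log\lambda_1$ and
$$x_j=\log\frac{\lambda_jt^{\alpha_j}}{c_j}\quad(k\ge3);\qquad x_2=\frac{\log(1/\nu_2)}{\sqrt\gamma\,t}-1,\quad x_j=\nu_{j-1}\log\frac1{\nu_j}-1\quad(k=2,\ j\ge3).$$
Thus the rates in (b) say that $x\to0$. Let $\omega_j=1/t$ if $k\ge3$ or $j=1$, and $\omega_j=1/\lambda_{j-1}$ otherwise. Put
$$N=\|g/r^2\|+\|g_t/r\|,\qquad \Omega_j=|\lambda_j'|/\lambda_j .$$
A solution is **tame** on an interval if $\iota_j=(-1)^{j-1}$ and, on that interval,
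$$|x|_\infty\le\delta,\qquad D+N\le1/t,\qquad \Omega_j\le2\alpha_j\omega_j\quad(j\ge2).$$

**Theorem 2 (classification).** *For $k,J\ge2$ there are $\delta>\delta'>0$ and $T_*$ with the following properties.*

*If $T\ge T_*$ and $|x(T,\lambda^0)|_\infty\le\delta'$, then exactly one pure $J$-bubble is tame on $[T,\infty)$ and has $\lambda(T)=\lambda^0$.*

*Conversely, every normalized pure $J$-bubble is one of these solutions for every sufficiently large $T$.*

**Corollary 3.** *For every $k\ge2$ there is exactly one pure two-bubble up to sign, scaling and time translation. It is smooth on all of $\mathbb R^{1+2}$. Up to these symmetries and time reversal, it is the only solution in $\mathcal H$ of energy $2\mathcal E(Q)$ that fails to scatter in some time direction. For $k=2$ it can be normalized so that $\lambda_2=e^{-4t/\sqrt\pi}(1+O(e^{-ct}))$.*

For $k\ge4$ this is the solution of [JL2], so the profile expansion proved there applies to it. We do not use or reprove that expansion.

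### Method

The main new point is that the absence of radiation acts as a smoothing boundary condition. It yields a *local a priori* $H^2$ estimate for every pure multi-bubble (Proposition 5.1). A rescaling argument then reduces rigidity to Liouville theorems for ODEs.

Our linear estimate is an energy-level version of the Morawetz estimates of Rodnianski–Sterbenz [RS] and Hwang–Kim [HK]. The use of an $H^2$ bound to justify the inner modulation equations is also from [HK]. We use the doubling argument of [PQS] and the backward construction and shooting method of [Me, Ma, CMM]. Parametrizing by positions follows the treatment of kink clusters in [JL5].

We take as known the Cauchy theory [ST; JL4, §2]: local well-posedness, persistence of regularity, finite propagation speed, local finiteness near the axis of $\|r^{-2/3}u\|_{L^3_tL^6}$, and concentration of energy at $r=0$ at a blow-up time. Throughout, $c>0$ denotes a small constant.

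## 2. Modulation

In this section $D$ is small. Write $Q_j=Q(r/\lambda_j)$ and
$$S_j=\sin Q_j\simeq\min(r/\lambda_j,\lambda_j/r)^k,\qquad Y_j=-\partial_{\lambda_j}\mathcal Q=\iota_jkS_j/\lambda_j,\qquad Y_j^1=-\lambda_j\partial_{\lambda_j}Y_j,$$
$$P_j=-2k^2S_j^2/r^2,\qquad\mathcal L_j=\mathcal L_0+P_j,\qquad\mathcal L=\mathcal L_0+\textstyle\sum_j P_j .$$
Then $\mathcal L_jY_j=0$, $\langle Y_j,Y_j^1\rangle=0$ and $\|Y_j\|^2=8k^2/\gamma$. Also put
$$\sigma_j=-\iota_j\iota_{j-1},\quad \nu_{ij}=\min\Big(\frac{\lambda_i}{\lambda_j},\frac{\lambda_j}{\lambda_i}\Big),\quad n_j=\nu_j^k+\nu_{j+1}^k,\quad\theta_j=\frac{\nu_j^{k/2}}{\lambda_j},\quad\mu=\sum_j\frac{\nu_j^k}{\lambda_j}.$$

We use the standard static modulation theory [JL4, §2], whose proofs work for any $Z$ as above. The conditions $z_j(g)=0$ determine $C^1$ scales, and
$$\langle\mathcal Lh,h\rangle\gtrsim\|h\|_H^2\ \text{ if all }z_j(h)=0,\qquad D^2\lesssim\sum\nu_j^k+\big(\mathcal E(u)-J\mathcal E(Q)\big)_+ . \tag{2.1}$$
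A pure $J$-bubble has energy $J\mathcal E(Q)$.

We have $S_iS_j\lesssim\nu_{ij}^k$, $z_j(Y_j)=\iota_j/\lambda_j$, $|z_j(Y_i)|\lesssim\nu_{ij}^k/\lambda_i$, and $|\langle Y_i,Y_j\rangle|+|\langle Y_i,Y_j^1\rangle|\lesssim\nu_{ij}^{k-1}$. Call a weight $\varpi>0$ *$a$-slow* if $|r\varpi'|\le a\varpi$. For $y=\sum\xi_iY_i$, $0\le s\le\frac32$, and $\frac56$-slow $\varpi$,
$$\sum\lambda_j^{-s}|\xi_j|\lesssim\sum\lambda_j^{1-s}|z_j(y)|,\qquad \sum\varpi(\lambda_j)|\xi_j|\lesssim\sum\varpi(\lambda_j)|\langle y,Y_j\rangle|. \tag{2.2}$$
Indeed, the off-diagonal entries of both weighted matrices are small.

Let $z_j^1$ be defined as $z_j$, with $rZ'$ in place of $Z$. Then
$$g_t=u_t+\sum\lambda_j'Y_j,\qquad \lambda_jz_j(g_t)=\lambda_j'z_j^1(g), \tag{2.3}$$
so $|\lambda_j'|+\|g_t\|\lesssim D$.

Put $\mathcal N(\lambda,g)=f(\mathcal Q+g)-\sum\iota_jf(Q_j)-k^2g$ and $R=\mathcal N(\lambda,0)$. The equation and its time derivative read
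$$u_{tt}=-\mathcal L_0g-r^{-2}\mathcal N=-(\mathcal L+V_0)g-r^{-2}R,\qquad (\partial_t^2+\mathcal L+V_1)u_t=0. \tag{2.4}$$
With $R_j=\sum_{i\ne j}S_iS_j(S_i+S_j)$, the addition formulas give
$$\begin{gathered}r^2(|V_0|+|V_1|)\lesssim D\sum S_j^{1/2}+g^2,\qquad |R|\lesssim\sum R_j\lesssim\sum n_jS_j,\\ S_j|f'(\mathcal Q+g)-f'(Q_j)|\lesssim R_j+S_j|g|.\end{gathered} \tag{2.5}$$
Define the force $\mathcal F_j(\lambda,g)=\|Y_j\|^{-2}\langle r^{-2}\mathcal N-P_jg,Y_j\rangle$.

**Lemma 2.1.** *For $m=0,1$ and $l\ne j$,*
$$\big|\partial_{\lambda_j}^m(\mathcal F_j-\gamma\sigma_j\theta_j^2\lambda_j)\big|\lesssim\lambda_j^{1-m}\big(D\theta_j^2+\nu_{j+1}^2\theta_{j+1}^2+\|g/r^2\|^2\big),$$
$$|\partial_{\lambda_l}\mathcal F_j|\lesssim\frac{\nu_{jl}^k}{\lambda_j\lambda_l},\qquad |\partial_g\mathcal F_j\,h|\lesssim\mu\|h\|_H+\mathfrak m(g)\mathfrak m(h),$$
*where $\mathfrak m(h)=\|r^{-3/2}h\|$.*

*Proof.* Write $\mathcal N-r^2P_jg=R+(f'(\mathcal Q)-f'(Q_j))g+O(g^2)$. The last two terms contribute $O(Dn_j)$ and $O(\lambda_j^2\|g/r^2\|^2)$ to $\lambda_j\mathcal F_j$.

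Expanding $\operatorname{Im}\prod_i e^{2\sqrt{-1}\,\iota_iQ_i}$ gives
$$R=-k^2\sum_{a\ne b}S_a^2\sin(2\iota_bQ_b)+O\Big(\sum_{a<b<d}S_aS_bS_d\Big).$$
Integrate against $\iota_jkS_j\,dr/r$. For $(a,b)=(j,j-1)$, use
$$\sin 2Q_{j-1}=4(r/\lambda_{j-1})^k+O((r/\lambda_{j-1})^{2k}),\qquad \int S_j^3(r/\lambda_j)^k\frac{dr}r=\frac2k .$$
This term gives $8k^2\sigma_j\nu_j^k+O(\nu_j^{2k})$. The other pair terms with $a=j$ give $O(\nu_{bj}^k)=O(D\nu_j^k+\nu_{j+1}^k)$. Every remaining integrand is bounded by $(S_jS_i)(S_aS_b)$ with $i\neq j$ and $a\ne b$, and gives $O(n_jD)$. Applying $\lambda_j\partial_{\lambda_j}$ preserves all these pointwise bounds. This proves the first estimate.

For the second, use $\partial_{\lambda_l}\mathcal N=-(f'(\mathcal Q+g)-f'(Q_l))Y_l$, where the bracket is $O(\sum S_i^2+g^2)$. The third follows from (2.5) and $S_j/\lambda_j\lesssim1/r$. ∎

Let $b_j=\|Y_j\|^{-2}\langle u_t,Y_j\rangle$ and $A_j=\|Y_j\|^{-2}\langle g_t-\sum_{i\ne j}\lambda_i'Y_i,Y_j\rangle$. Define $A_j^1$ as $A_j$, but pairing with $Y_j^1$. Then
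$$\lambda_j'=-b_j+A_j,\qquad b_j'=-\mathcal F_j-\frac{\lambda_j'}{\lambda_j}A_j^1,\qquad |A_j|+|A_j^1|\lesssim\lambda_jE_j, \tag{2.6}$$
where
$$E_j=e_j+\sum_{i<j}\nu_{ij}^{k-2}\Omega_i+\sum_{i>j}\nu_{ij}^k\Omega_i,\qquad e_j=\int|g_t|\min(1,r^2/\lambda_j^2)\frac{dr}r.$$
Cauchy–Schwarz gives
$$e_j^3\lesssim D\,\mathfrak m(g_t)^2,\qquad e_j\lesssim N(1+|\log\lambda_j|)^{1/2}+D,\qquad \lambda_je_j\lesssim(\lambda_jND)^{1/2}. \tag{2.7}$$
For the first bound, optimize $e_j\lesssim a^{1/2}\mathfrak m(g_t)+\|g_t\|/a$ over $a>0$.

## 3. Linear estimates

### Static estimates

Let $\mathcal A_j=-\partial_r+k\cos Q_j/r$. Then
$$\mathcal A_j^*\mathcal A_j=\mathcal L_j,\qquad \mathcal A_j\mathcal A_j^*=-\Delta+U_j/r^2,\qquad U_j=k^2+1+2k\cos Q_j .$$
The function $U_j$ is decreasing in $r$, and $U_j\ge1$ because $k\ge2$.

For $G\perp Y_j$ define
$$\mathcal B_jG=\frac1{rS_j}\int_0^rS_jG\,s\,ds=-\frac1{rS_j}\int_r^\infty S_jG\,s\,ds,$$
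and put $\mathcal B_jY_j=0$. Thus $\mathcal B_j$ inverts $\mathcal A_j^*:H\to Y_j^\perp$.

**Lemma 3.1.**

(a) *If $\varpi$ is $\frac56$-slow, then $\|\varpi|\mathcal B_jG|_1\|\lesssim\|\varpi G\|$.*

(b) *If $\varpi$ is $\frac{11}6$-slow, then $\|\varpi|h|_1\|\lesssim\|\varpi\mathcal A_jh\|+\varpi(\lambda_j)|z_j(h)|$.*

(c) *Let $\varpi$ be $\frac23$-slow, $h\in H$, $\|\varpi h/r^2\|<\infty$, and $\mathcal Lh=G+\sum\beta_jY_j$. If the $\nu_j$ are small, then*
$$\|\varpi h/r^2\|+\sum\varpi(\lambda_j)|\beta_j|\lesssim\|\varpi G\|+\sum\varpi(\lambda_j)\lambda_j^{-1}|z_j(h)|.$$

*Proof.* (a) Since $\|\varpi^{\pm1}Y_j\|\simeq\varpi(\lambda_j)^{\pm1}$, we may assume $G\perp Y_j$. Use the first formula for $r<\lambda_j$ and the second for $r>\lambda_j$. In the variable $\log r$, they bound $|\mathcal B_jG|$ by the convolution of $r|G|$ with $e^{-(k-1)|\cdot|}$. Apply Young's inequality. The derivative is controlled by the equation $\mathcal A_j^*\mathcal B_jG=G$.

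(b) Write $h=CS_j-S_j\int_{\lambda_j}^rS_j^{-1}\mathcal A_jh\,ds$. The kernel is now bounded by $e^{-k|\cdot|}$, and $z_j(h)$ determines $C$.

(c) Pair the equation with $Y_j$ and use $\mathcal LY_j=\sum_{i\ne j}P_iY_j$ and (2.2). This bounds $\sum\varpi(\lambda_j)|\beta_j|$, and hence $\|\varpi\mathcal Lh\|$, by $C\|\varpi G\|+o(1)\|\varpi h/r^2\|$.

The weight $\varpi_j=\varpi S_j^{1/(6k)}$ is $\frac56$-slow. Apply (a) with $\varpi_j$ and (b) with $\varpi_j/r$ to $\mathcal L_jh=\mathcal Lh-\sum_{i\ne j}P_ih$:
$$\|\varpi_jh/r^2\|\lesssim\|\varpi\mathcal Lh\|+o(1)\|\varpi h/r^2\|+\varpi(\lambda_j)\lambda_j^{-1}|z_j(h)|.$$
Finally, $r^2\mathcal L_0$ has Green function $e^{-k|\cdot|}/2k$ in $\log r$. Therefore $\|\varpi h/r^2\|\lesssim\|\varpi\mathcal Lh\|+\sum\|\varpi_jh/r^2\|$, and we absorb the small terms. ∎

### Spacetime estimates

Let $I=[t_0,t_1]$. In this subsection $J=0$ is allowed. Consider a family of at most $2J+1$ positive $C^1$ functions $\rho(t)$ that contains the $\lambda_j$. It is *admissible* if, for a small constant $\varepsilon_0$,
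$$\nu_j\le\varepsilon_0,\qquad|\rho'|\le\varepsilon_0,\qquad\int_I|\rho'|^{4/3}\rho^{-1}dt\le\varepsilon_0 .$$
Let $\psi(y)=y^{1/3}/(1+y^{1/3})$, $w_\rho=\partial_r(\psi(r/\rho))$, $w_j=w_{\lambda_j}$ and $w=\sum_\rho w_\rho$. The weights $w_\rho^{\pm1/2}$ and $w^{\pm1/2}$ are $\frac23$-slow, and
$$rw_\rho\simeq\min(r/\rho,\rho/r)^{1/3},\qquad S_j^{1/2}\lesssim rw_j,\qquad|Y_j|\lesssim w_j .$$

For a pair $\mathbf h=(h,\dot h)$ let $\ell_\rho=\|w_\rho^{1/2}(|h|_1+|\dot h|)\|$, $\ell_j=\ell_{\lambda_j}$ and $\ell^2=\sum\ell_\rho^2$. Define
$$\|\mathbf h\|_{\mathcal S}^2=\sup_I\|\mathbf h\|_{\mathcal H}^2+\int_I(\ell^2+\mathfrak m(h)^2)\,dt,\qquad\|G\|_*=\|w^{-1/2}G\|,\qquad\|h\|_{\mathcal W}=\|r^{-2/3}h\|_{L^3_tL^6}.$$
We will use
$$\|Y_j\|_*+\|Y_j^1\|_*\lesssim\lambda_j^{1/2},\qquad\|R_j/r^2\|_*\lesssim\sum_{i\ge j}n_i\lambda_i^{-1/2}. \tag{3.1}$$

Integrating $\partial_r(r^{-1/2}h^2)$ gives $\sup r^{-1/2}h^2\lesssim\mathfrak m(h)\|h\|_H$. Hence $\|h^3/r^2\|\lesssim\|h\|_H\mathfrak m(h)^2$, and
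$$\|h\|_{\mathcal W}\lesssim\|\mathbf h\|_{\mathcal S},\qquad\|r^{-2}h_1h_2h_3\|_{L^1L^2}\le\prod\|h_i\|_{\mathcal W}. \tag{3.2}$$
Call a potential $V$ *small* if $|V|\lesssim\varepsilon_0w/r+v^2/r^2$ for some $v$ with $\|v\|_{\mathcal W}\lesssim\varepsilon_0$.

**Proposition 3.2.** *Let the scales be admissible and $V$ small. Suppose that $\mathbf h\in C(I;\mathcal H)$ satisfies $z_j(h)=\langle\dot h,Y_j\rangle=0$ and*
$$h_t=\dot h+\sum p_jY_j+F,\qquad\dot h_t=-(\mathcal L+V)h+\sum\beta_jY_j+G+G_0,$$
*with $p_j,\beta_j\in L^1$, $F\in L^1H$ and $Vh,G,G_0\in L^1L^2$. Put $\mathfrak f=\||F|_1\|_*+\|G\|_*$. Then*
$$\|\mathbf h\|_{\mathcal S}\lesssim\|\mathbf h(t_1)\|_{\mathcal H}+\|\mathfrak f\|_{L^2(I)}+\|G_0\|_{L^1L^2}.$$

*Proof.* The multiplier identities below extend to energy solutions with integrable sources by approximation. The case $J=0$, $V=0$ shows in particular that $\|\mathbf h\|_{\mathcal S}<\infty$.

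By (3.2), $Vh$ can be put into $G+G_0$ and absorbed, so assume $V=0$. Changing the $\beta_j$, assume $G_0\perp Y_j$. Let $o(1)$ refer to $\varepsilon_0\to0$, and set
$$\mathrm{Err}=o(1)\ell^2+\mathfrak f\ell+\mathfrak f^2+\|G_0\|\|\mathbf h\|_{\mathcal H}+\varepsilon_0^{-1/3}\sum_\rho\frac{|\rho'|^{4/3}}\rho\|\mathbf h\|_{\mathcal H}^2 .$$

*Step 1: multipliers and energy.* Scale separation gives $\lambda_j^{1/2}|\langle h,\mathcal LY_j\rangle|=o(1)\ell$. Differentiate the orthogonality conditions and invert the almost diagonal matrices of (2.2). This yields
$$\lambda_j^{-1/2}|p_j|\lesssim\ell_j+o(1)\ell+\mathfrak f,\qquad\lambda_j^{1/2}|\beta_j|\lesssim o(1)\ell+\mathfrak f. \tag{3.3}$$
Since $|\partial_tP_j|\lesssim\varepsilon_0w_j/r^2$, it follows that
$$\Big|\frac d{dt}\big(\|\dot h\|^2+\langle\mathcal Lh,h\rangle\big)\Big|\lesssim\mathrm{Err}. \tag{3.4}$$

*Step 2: a Morawetz identity.* Suppose that $q_t=\dot q+\hat F$ and $\dot q_t=\Delta q-Uq/r^2+\hat G$, with $U\ge1$ bounded and nonincreasing in $r$. For $\Psi=\psi(r/\rho)$ or $\Psi=1$, let $M=-\langle\Psi\dot q,q_r+q/(2r)\rangle$.

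Put $\phi=r^{1/2}q$, $\dot\phi=r^{1/2}\dot q$ and $W=(U-\frac14)/r^2$. Apart from the terms containing $\hat F,\hat G,\Psi_t$, the derivative $M'$ equals
$$\tfrac12\int\big(\Psi_r(\dot\phi^2+\phi_r^2)-(\Psi W)_r\phi^2\big)dr .$$
Since $r\Psi_r\le\Psi$, we have $-(\Psi W)_r\ge\frac34\Psi r^{-3}$. Therefore
$$M'\ge c\int\Big(\Psi_r(\dot q^2+|q|_1^2)+\frac{\Psi q^2}{r^3}\Big)r\,dr-C\int\Big(\Psi|\hat F|_1|\dot q|+\Psi|\hat G||q|_1+|\Psi_t||\dot q||q|_1\Big)r\,dr. \tag{3.5}$$
Moreover
$$|\Psi_t|=|\rho'|\frac r\rho w_\rho\lesssim\varepsilon_0w_\rho+\varepsilon_0^{-1/3}|\rho'|^{4/3}/\rho,$$
as one sees by distinguishing whether $|\rho'|r/\rho\le\varepsilon_0$. So the $\Psi_t$ term will be $O(\mathrm{Err})$.

*Step 3: the $j$-th bubble.* Take $q=\mathcal B_j\dot h$, $\dot q=-\mathcal A_jh$ and $\Psi=\psi(r/\lambda_j)$, and call the functional $M_j$. The system of Step 2 holds with $U=U_j$ and
$$\hat F=\mathcal B_j\Big(-\sum_{i\ne j}P_ih+\sum\beta_iY_i+G+G_0-(\partial_t\mathcal A_j)q\Big),$$
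$$\hat G=-\sum_{i\ne j}p_i\mathcal A_jY_i-\mathcal A_jF-(\partial_t\mathcal A_j)h.$$
By Lemma 3.1(a),(b), the norms $\|\cdot\|_{\mathcal H}$ and $\ell_\rho$ of $(q,\dot q)$ are equivalent to those of $\mathbf h$. By (3.3) and $|\partial_t\mathcal A_j|\lesssim\varepsilon_0w_j/r$, all source terms contribute $O(\mathrm{Err})$, except for the two sums over $i\ne j$. Their $i$-th terms contribute at most
$$C\ell_i\,\big\|\Psi w_i^{-1/2}\big(|\mathcal B_j(P_ih)|_1+|p_i\mathcal A_jY_i|\big)\big\| .$$
For $i<j$, use $\Psi\le1$ to bound this by $C\ell_i^2+C\,\mathrm{Err}$. For $i>j$, use $\Psi\le(r/\lambda_j)^{1/6}$ and Lemma 3.1(a) with the weight $r^{1/6}w_i^{-1/2}$. This gains a factor $\nu_{ij}^{1/6}$. Hence
$$M_j'\ge c\ell_j^2-C\sum_{i<j}\ell_i^2-C\,\mathrm{Err}.$$

*Step 4: conclusion.* Apply (3.5) to $\mathbf h$ itself, with $U=k^2$, for $\Psi=1$ and for each $\Psi=\psi(r/\rho)$. This controls $\mathfrak m(h)^2$ and $\ell_\rho^2$, with errors $C\sum\ell_j^2+C\,\mathrm{Err}$.

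All the functionals are $O(\|\mathbf h\|_{\mathcal H}^2)$. Integrating, and inducting on $j$, we obtain
$$\int_I(\ell^2+\mathfrak m(h)^2)\lesssim\sup_I\|\mathbf h\|_{\mathcal H}^2+\int_I\mathrm{Err}.$$
Combine this with (3.4) and (2.1), and absorb. ∎

**Corollary 3.3.** *Under the same assumptions on scales, potential and sources, suppose that $(v,v_t)\in C(I;\mathcal H)$ and $v_{tt}+(\mathcal L+V)v=G+\sum\beta_jY_j$. Let $\mathfrak d_j=|z_j(v)|+\lambda_j|z_j(v_t)|$. Then*
$$\|(v,v_t)\|_{\mathcal S}\lesssim\|(v,v_t)(t_1)\|_{\mathcal H}+\big\|\|G\|_*\big\|_{L^2_t}+\sum_j\big(\|\mathfrak d_j\|_{L^\infty_t}+\|\lambda_j^{-1/2}\mathfrak d_j\|_{L^2_t}\big).$$

*Proof.* As before, $Vv$ is a source that can be absorbed. Write $v=h+\sum\xi_jY_j$ and $v_t=\dot h+\sum\eta_jY_j$, with $z_j(h)=\langle\dot h,Y_j\rangle=0$. For $s=0,\frac12$, (2.2) gives
$$\sum\lambda_j^{-1-s}|\xi_j|\lesssim\sum\lambda_j^{-s}\mathfrak d_j,\qquad\sum\lambda_j^{-s}|\eta_j|\lesssim\sum\lambda_j^{-s}(\mathfrak d_j+\lambda_j|z_j(\dot h)|).$$
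The pair $\mathbf h$ has the additional sources $F=-\sum\xi_j\partial_tY_j$ and $-\sum(\xi_j\mathcal LY_j+\eta_j\partial_tY_j)$. They add $O(\sum\lambda_j^{-1/2}\mathfrak d_j+\varepsilon_0\ell)$ to $\mathfrak f$. Apply Proposition 3.2. The same bounds control the $\mathcal S$ norm of $(\xi_jY_j,\eta_jY_j)$. ∎

## 4. Absence of radiation and smoothness

Let $u$ be a pure multi-bubble. Put $\partial_\pm=\partial_t\pm\partial_r$, $\phi=r^{1/2}u$ and $f_1(u)=u/4-f(u)$. Then $\partial_+\partial_-\phi=r^{-3/2}f_1(u)$.

Since $|\lambda_1'|\lesssim D\to0$, we have $\lambda_1=o(t)$. Also $u$ is bounded. Hence $\partial_-\phi(t+s,\cdot+s)\to0$ in $L^2_{\rm loc}(dr)$ as $s\to\infty$, and
$$\partial_-\phi(t,r)=-\int_0^\infty(r+s)^{-3/2}f_1(u(t+s,r+s))\,ds. \tag{4.1}$$
By induction, every $\partial_-^iu$ is continuous for $r>0$ and is $O(r^{-i})$.

Let $X[v]=r^{-1/2}\partial_-(r^{1/2}v)$. Differentiating (4.1) in $t$ and using Minkowski's inequality gives
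$$\|X[u_t](t)\|_{L^2(r>a)}\lesssim a^{-1}\sup_{s\ge t}\|u_t(s)\|\qquad(a>0). \tag{4.2}$$

Fix a smooth nonincreasing $\chi$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$, with $|\chi'|\lesssim_\vartheta\chi^\vartheta$ for every $\vartheta<1$. On $I=[t_0,t_0+L]$ let $\zeta=\chi((t-t_0+r)/L)$. Since $\partial_-\zeta=0$,
$$[\partial_t^2-\Delta,\zeta]v=2\zeta_tX[v],\qquad\zeta X[v]=X[\zeta v].$$
Include the constant $L$ among the scales. Then $w^{-1/2}\lesssim L^{1/2}(r/L)^{1/3}$ for $r\le L$. Apply Young's inequality to $(r/L)^{1/12}\zeta^\vartheta$. For every $\kappa>0$ and $m\ge1$ we get
$$w^{-1/2}|\zeta_t|\le L^{-1/2}(r/L)^{1/4}\big(\kappa\zeta+C_{\kappa,m}(r/L)^m\big)\mathbf 1_{r\le L}. \tag{4.3}$$

**Proof of Theorem 1(a).** We prove by induction on $m$ that, near each point $(t_*,0)$, the functions $\partial_t^lu$ with $l\le m$ have bounded local $\mathcal H$ norm and finite $\mathcal W$ norm. In particular they are bounded there. The case $m=0$ is the Cauchy theory.

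Assume the claim for $m$. Apply $\partial_-^i\partial_t^l$ to
$$2\partial_-\partial_t\phi=\partial_-^2\phi+r^{-3/2}f_1(u)$$
and induct on $l\le m$, for all $i$ at once. This shows that each $\partial_-^{i+1}\partial_t^{l+1}\phi$ is bounded by a negative power of $r$ near $(t_*,0)$.

Let $v$ be a difference quotient in time of $\partial_t^mu$. Then $|X[v]|\lesssim r^{-C}$, uniformly in the step. Take $L$ small and $t_0=t_*-L/4$.

The function $f(u)-k^2u$ vanishes to third order at $0$. So $r^2(\partial_t^2+\mathcal L_0)v$ is bounded by $C(u^2+\bar u^2)|v|$, where $\bar u$ is a time translate of $u$, plus products of three functions bounded in $\mathcal W$ by the induction hypothesis. Apply Proposition 3.2 with $J=0$ to $\mathbf v=(\zeta v,(\zeta v)_t)$. By (3.2) and (4.3),
$$\|\mathbf v\|_{\mathcal S}\le\big(C\kappa+o_{L\to0}(1)\big)\|\mathbf v\|_{\mathcal S}+C_{\kappa,L},$$
uniformly for small steps. This proves the claim for $m+1$.

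Each $v=\partial_t^mu$ is therefore bounded near the axis, and solves
$$(k^2-(r\partial_r)^2)v=-r^2v_{tt}-\partial_t^m(f(u)-k^2u).$$
The comparison principle gives $v=O(r)$, by induction on $m$. Variation of constants improves $O(r^a)$ for all $m$ to $O(r^{\min(a+1,k)})$ for all $m$.

Thus $U=r^{-k}u$ has locally bounded time derivatives of every order. It solves a wave equation on $\mathbb R^{1+(2k+2)}$ whose nonlinearity is smooth in $(r^2,U)$. Elliptic regularity in the space variables makes $U$ smooth near the axis.

Every incoming ray reaches this smooth region. Integrating $\partial_-(\partial_+^i\phi)=\partial_+^{i-1}(r^{-3/2}f_1(u))$ along incoming rays shows, by induction, that all $\partial_+^i\phi$ are continuous for $r>0$. So are all $\partial_-^i\phi$. Hence $\phi$ is smooth for $r>0$. ∎

## 5. The a priori $H^2$ estimate

Put $K=\sum_j(|\lambda_j'|^4+\nu_j^{2k})\lambda_j^{-3}$, and note that $\mu^3\lesssim K$. Let $u$ be a smooth solution on $I=[t_0,t_1]$ with
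$$D\le\varepsilon,\qquad\int_IK^{1/3}\le\varepsilon,$$
where $\varepsilon$ is small. The $\lambda_j$ are then admissible. We may add other admissible scales to the family. We consider two cases.

* **(A)** $u$ is a pure multi-bubble and $D\le\varepsilon$ on $[t_0,\infty)$. Set $L=t_1-t_0$, $I'=[t_0,t_0+L/4]$ and $B^2=\int_I(K+DN^3)+\varepsilon L^{-2}$.
* **(B)** $(u_t,u_{tt})\in C(I;\mathcal H)$ and $g(t_1)=g_t(t_1)=0$. Set $L=\infty$, $\zeta=1$, $I'=I$ and $B^2=\int_I(K+DN^3)+\mu(t_1)^2$.

In both cases $N$ is finite and continuous, by smoothness. Put $B_1^2=B^2+B/L$ and
$$\Xi=\|w^{1/2}g/r^2\|+\mathfrak m(g_t)+\|w^{1/2}u_{tt}\|_{L^2(r<L/4)}.$$

**Proposition 5.1.** *We have $\|(g,g_t)\|_{\mathcal S(I)}\lesssim\sup_ID$, and*
$$N+\big\||u_{tt}|+|g_t|_1\big\|_{L^2(r<L/4)}\lesssim B_1+\mu\ \text{ on }I',\qquad\int_{I'}\Xi^2\lesssim B_1^2 .$$

*Proof. Step 1: the energy level.* By (2.3) and (2.4),
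$$g_{tt}+(\mathcal L+V_0)g=-R/r^2+\sum\lambda_j'\partial_tY_j+\sum\lambda_j''Y_j. \tag{5.1}$$
By (3.1), the squared $*$-norm of the first two terms on the right is $O(D^{8/3}K^{1/3})$. The defects $\mathfrak d_j=|\lambda_j'z_j^1(g)|$ can be absorbed. By (2.5), $V_0$ is small as long as $\|g\|_{\mathcal W}$ is small. Corollary 3.3 and continuity in the left endpoint give the first assertion. In particular $V_1$ is small.

*Step 2: projecting $\zeta u_t$.* Write
$$\zeta u_t=h+\sum\xi_jY_j,\qquad(\zeta u_t)_t=\dot h+\sum\eta_jY_j,\qquad z_j(h)=\langle\dot h,Y_j\rangle=0.$$
We have $|z_j(\zeta g_t)|\lesssim\min(N,D/\lambda_j)$. Using (2.4) and moving $\mathcal L$ onto $\zeta Y_j$, we also have
$$|\langle(\zeta u_t)_t,Y_j\rangle|\lesssim\min(N+\mu+D/L,\;D/\lambda_j).$$
Let $\mathcal K=K+DN^3+\varepsilon L^{-3}$, so that $\int_I\mathcal K\le B^2$. By (2.2), $|\xi_j|\lesssim D$ and
$$\lambda_j^{-3/4}(|\xi_j|+|\lambda_j'|)+\lambda_j^{1/4}\big(|\eta_j|+\min(N,D/\lambda_j)\big)\lesssim\mathcal K^{1/4}. \tag{5.2}$$

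The pair $\mathbf h$ solves the system of Proposition 3.2 with $V=V_1$ and
$$F=-\sum\xi_j\partial_tY_j,\qquad G=-\sum\eta_j\partial_tY_j-\sum\xi_j(\mathcal L+V_1)Y_j+2\zeta_tX[u_t].$$
Here $(\mathcal L+V_1)Y_j=r^{-2}(f'(u)-f'(Q_j))Y_j$. By (2.5) and (3.1), the $j$-th terms of the three sums contribute to $\mathfrak f$ at most a constant times
$$\frac{|\xi_j\lambda_j'|}{\lambda_j^{3/2}}+\frac{|\eta_j\lambda_j'|}{\lambda_j^{1/2}}+\frac{|\xi_j|}{\lambda_j}\Big(\sum_{i\ge j}n_i\lambda_i^{-1/2}+\lambda_j^{1/2}\min(N,D/\lambda_j)\Big)\lesssim\mathcal K^{1/2}.$$

The commutator is present only in case (A). We have
$$|X[\zeta u_t]|\lesssim|\dot h|+|h|_1+\sum(|\eta_j|+|\xi_j|/r)|Y_j|.$$
Therefore (4.2), (4.3) with $m=1$, and (5.2) give
$$\int_I\|\zeta_tX[u_t]\|_*^2\lesssim\kappa^2\|\mathbf h\|_{\mathcal S}^2+L^{-3/2}\int_I\mathcal K^{1/2}+C_\kappa\varepsilon^2L^{-2}.$$
The middle term is at most $B/L$.

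At $t_1$ we have $\mathbf h=0$ in case (A), and $\|\mathbf h\|_{\mathcal H}\lesssim\mu$ in case (B). Taking $\kappa$ small gives $\|\mathbf h\|_{\mathcal S}\lesssim B_1$.

*Step 3: recovering $g$.* On $I'$ we have $\zeta=1$ for $r\le L/4$, and
$$\mathcal L(\zeta g)=-\dot h-\sum\eta_jY_j+\zeta_tu_t+[\mathcal L,\zeta]g-\zeta R/r^2-V_0\zeta g .$$
Also $|V_0|\lesssim\varepsilon r^{-2}$ and $z_j(\zeta g)=-z_j((1-\zeta)g)$. For $\varpi=1$ and $\varpi=w^{1/2}$, Lemma 3.1(c) gives
$$\|\varpi g/r^2\|+\sum\varpi(\lambda_j)|\eta_j|\lesssim\|\varpi\dot h\|+\sum\varpi(\lambda_j)\frac{n_j}{\lambda_j}+\varpi(L)\frac\varepsilon L .$$
Since $w\lesssim1/r$, and $u_{tt}=\dot h+\sum\eta_jY_j$ for $r<L/4$, this proves the bounds on $g$ and $u_{tt}$.

Finally,
$$g_t=h+(1-\zeta)u_t+\sum(\xi_j+\lambda_j')Y_j.$$
By (2.3) and (5.2), $|z_j(g_t)|\lesssim\|g/r^2\|$ and $\lambda_j^{-1/2}|z_j(g_t)|\lesssim\mathcal K^{1/2}$. Estimate the coefficients $\xi_j+\lambda_j'$ by (2.2), with $s=1$ and $s=\frac32$. This gives the bounds on $g_t$. ∎

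## 6. Signs and rates

Let $u$ be a pure $J$-bubble. If $k\ge3$, put $n=J$ and $L_*(t)=t$. If $k=2$, we argue by downward induction on $n=J,\dots,2$, and put $L_*=\lambda_{n-1}=1/\theta_n$. In both cases let
$$\Theta=N+\sum_{j\le n}(\Omega_j+\theta_j)+\Theta_{\rm in},\qquad\Theta_{\rm in}=\sum_{j>n}\nu_j^{1/10}(\Omega_j+\theta_j).$$

For $k=2$ let $\tau_j=\int^t\theta_j$. It tends to infinity, because $\lambda_{j-1}=o(t)$. The induction hypothesis is that, for each $j>n$,
$$\log\nu_j\sim-\sqrt\gamma\,\tau_j,\quad\log\lambda_l=o(\tau_j)\ (l<j),\quad\int_t^{t+\lambda_{j-1}(t)}\Omega_j^3\lesssim\theta_j(t)^2,\quad|\lambda_j'|\lesssim\nu_j^{1/2}. \tag{6.1}$$
Summing over unit steps in $\tau_j$ gives $\int_t^\infty\Theta_{\rm in}^3\lesssim\sum_{j>n}e^{-c\tau_j}$. Thus in all cases
$$L_*^2\int_t^\infty\Theta_{\rm in}^3\to0,\qquad K=o(\Theta^3),\qquad\Omega_1=o(\Theta). \tag{6.2}$$
The last relation follows from (2.1), which gives $\Omega_1\lesssim D/\lambda_1\lesssim\sum\nu_j\theta_j$.

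### 6.1. Limit equations

A *frame* is a sequence $t_i\to\infty$, $0<L_i\le L_*(t_i)$, such that $L_i\Theta(t_i+L_is)$ is bounded in $L^3_{\rm loc}$. We only use frames with $L_i=o(t_i)$, where $s\in\mathbb R$, or with $L_i=t_i$, where $s>-1$.

On each compact $s$-interval, (6.2) and Hölder's inequality show that Proposition 5.1(A) applies with $\varepsilon\to0$ and $L_iB_1\to0$. Together with (2.7), this gives
$$L_i(N+e_j+\Theta_{\rm in}+\Omega_1)\to0\ \text{ in }L^3_{\rm loc},\qquad N\lesssim\mu+o(L_i^{-1})\ \text{ locally uniformly}. \tag{6.3}$$

Pass to a subsequence. For $j\le n$, the ratio $\lambda_j(t_i+L_is)/\lambda_j(t_i)$ converges locally uniformly to some $y_j>0$, because its logarithm is bounded in $W^{1,3}_{\rm loc}$. We have $y_1=1$. Also $L_i\theta_j\to\bar\theta_j=C_jy_j^{k/2-1}y_{j-1}^{-k/2}$ for some $C_j\ge0$.

Suppose that $k\ge3$, or that $L_i\Omega_l\to0$ in $L^3_{\rm loc}$ for all $l<j$. Then $L_iE_j\to0$ in $L^3_{\rm loc}$. By Lemma 2.1, the errors in the two rescaled equations (2.6) tend to zero in $L^3_{\rm loc}$ and $L^{3/2}_{\rm loc}$ respectively. Hence
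$$y_j''=\gamma\sigma_j\bar\theta_j^2y_j . \tag{6.4}$$
Moreover, $L_ib_j/\lambda_j(t_i)\to-y_j'$ locally uniformly, and the convergence to $y_j$ is strong in $W^{1,3}_{\rm loc}$.

**Lemma 6.1.** *For every $t_i\to\infty$, the choice $L_i=L_*(t_i)$ is a frame.*

*Proof.* Define a continuous positive function $L_0(t)$ by $L_0^2\int_t^{t+L_0}\Theta^3=1$. It suffices to prove $L_0\gtrsim L_*$ for large $t$.

Otherwise there are $t_i'\to\infty$ and $M_i\to\infty$ with $M_iL_0(t_i')=o(L_*(t_i'))$. Start at $t=t_i'$. Whenever some point within distance $M_iL_0(t)$ has $L_0<L_0(t)/2$, move to that point. The total displacement is $o(L_*(t_i'))$, so the process stops, at some $t_i$. Then $L_i=L_0(t_i)=o(L_*(t_i))$ defines a frame on $\mathbb R$.

We show by induction on $j\le n$ that $y_j=1$ and $C_j=0$. Given this for the smaller indices, (6.4) reads $y_j''=\gamma\sigma_jC_j^2y_j^{k-1}$ on $\mathbb R$.

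If $k=2$, then $C_j=0$ because $\theta_j\le1/L_*$. If $k\ge3$ and $C_j\ne0$, there is no positive solution on $\mathbb R$: it would be strictly concave, or it would blow up in finite time. So $C_j=0$ in both cases. Then $y_j$ is affine and positive, hence constant.

Therefore $L_i\Theta\to0$ in $L^3_{\rm loc}$. This contradicts the definition of $L_0$. ∎

### 6.2. The case $k\ge3$

Use the variable $s=t/t_i\in(0,\infty)$. We show by induction that $y_j=s^{-\alpha_j}$ for every limit.

The function $W(t)=t\theta_j(t)$ is bounded, by Lemma 6.1. Since $(k-2)\alpha_j=2+k\alpha_{j-1}$, the induction hypothesis gives
$$W(st_i)/W(t_i)\to(s^{\alpha_j}y_j(s))^{(k-2)/2}.$$
If $W(t_i)\to0$, then $y_j$ is affine and positive on $(0,\infty)$, hence nondecreasing. The limit above is then at most $\frac12$ at $s=\frac12$. So $W(t/2)<W(t)$ whenever $t$ is large and $W(t)$ is small. Iterating backward shows that $\liminf W>0$.

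Thus $v=s^{\alpha_j}y_j$ is bounded above and away from zero. As a function of $\log s\in\mathbb R$, it solves
$$v''-(2\alpha_j+1)v'+\alpha_j(\alpha_j+1)v=\gamma\sigma_jC_j^2v^{k-1}.$$
Evaluate along approximate maxima and minima, at which $v'\to0$ and $v''$ has asymptotically the appropriate sign. This gives
$$\gamma\sigma_jC_j^2(\sup v)^{k-2}\le\alpha_j(\alpha_j+1)\le\gamma\sigma_jC_j^2(\inf v)^{k-2}.$$
Hence $\sigma_j=1$ and $v=1$. This closes the induction, and shows that
$$\gamma t^2\theta_j^2\to\alpha_j(\alpha_j+1),\qquad tb_j/\lambda_j\to\alpha_j,\qquad\lambda_j=t^{-\alpha_j+o(1)} .$$
By (2.1), $\Omega_1\lesssim t^{-1-c}$, so $\lambda_1$ has a positive finite limit. The limits of $t\theta_j$ now give Theorem 1(b).

### 6.3. The case $k=2$

In the frames of Lemma 6.1, $\bar\theta_j=0$ for $j<n$ and $\bar\theta_n=1$. So $y_j=1$ for $j<n$, and $y_n''=\gamma\sigma_ny_n$ on $\mathbb R$. Positivity forces $\sigma_n=1$.

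Let $a_m$ be the value of $\nu_n$ at $\tau_n=m$. Then
$$a_{m+1}+a_{m-1}=(2\cosh\sqrt\gamma+o(1))a_m.$$
By Poincaré's theorem on linear recurrences, $a_{m+1}/a_m$ tends to one of $e^{\pm\sqrt\gamma}$. Since $a_m\to0$, the limit is $e^{-\sqrt\gamma}$. Hence every limit $y_n$ equals $e^{-\sqrt\gamma s}$, and $b_n/\nu_n\to\sqrt\gamma$.

This gives the first three statements of (6.1) for $j=n$. By (6.1) for $j>n$, we have $\mu=\sum\nu_j\theta_j\lesssim\theta_n$ and $\nu_{n+1}\lesssim\nu_n$. So $N\lesssim\theta_n$, by (6.3). Then (2.6) and (2.7) give
$$|\lambda_n'|\lesssim\nu_n+(\lambda_nN)^{1/2}+\nu_{n+1}\lesssim\nu_n^{1/2}.$$
The induction is complete.

Now $\Omega_1\lesssim\nu_2\theta_2$ is integrable, so $\lambda_1$ has a positive finite limit. After normalization, $\tau_2\sim t$. Since $\nu_j(\tau_j+s)/\nu_j(\tau_j)\to e^{-\sqrt\gamma s}$ locally uniformly,
$$\tau_{j+1}=\int\nu_j^{-1}d\tau_j\sim\frac1{\sqrt\gamma\,\nu_j}.$$
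Together with (6.1), this proves Theorem 1(b).

### 6.4. Eventual tameness

We first record some consequences of $|x|_\infty\le\delta$, for small $\delta$ and large $t$. Let $\lambda,\tilde\lambda$ be two such configurations. Call a configuration *mixed* if its $j$-th entry lies between $\lambda_j$ and $\tilde\lambda_j$ for each $j$.

For $k\ge3$, mixed configurations have $\lambda_j\simeq t^{-\alpha_j}$, and $\theta_j\simeq1/t$ for $j\ge2$.

For $k=2$, the numbers $l_j=\log(1/\nu_j)$ satisfy $l_2\simeq t$ and $l_{j+1}\simeq e^{l_j}$. By induction, $\min(l_{j+1},\tilde l_{j+1})/\max(l_j,\tilde l_j)\to\infty$. Consequently, for any fixed $M$ and large $t$,
$$\lambda_2\le e^{-t},\qquad\max(\lambda_{j+1},\tilde\lambda_{j+1})\le\min(\lambda_j,\tilde\lambda_j)^M\ \ (j\ge2),\qquad|\log\lambda_j|\lesssim t\omega_j. \tag{6.5}$$

In both cases, all mixed configurations satisfy
$$\nu_j^{k/2}\lesssim t^{-1-c},\qquad\mu+n_j\lambda_j^{-3/2}\lesssim t^{-2},\qquad\nu_j\theta_j^2\lesssim t^{-2-c}. \tag{6.6}$$
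Moreover,
$$t^{-3/2}(1+|\log\lambda_j|)^{1/2}+\sum_{i<j}\nu_{ij}^{k-2}\omega_i+\sum_{i>j}\nu_{ij}^k\omega_i\lesssim t^{-c}\omega_j . \tag{6.7}$$
This remains true when the two sums are computed from $\tilde\lambda$.

Return to the normalized solution $u$. Lemma 6.1 (with $n=2$ if $k=2$), the rates, and the bound $K+DN^3\lesssim D\Theta^3+\Theta_{\rm in}^3$ give
$$\int_t^\infty(K+DN^3)\lesssim t^{-3}.$$
By Hölder's inequality on dyadic intervals, $K^{1/3}$ is integrable. Let $L\to\infty$ in Proposition 5.1(A):
$$N+\|u_{tt}\|+\|g_t\|_H\lesssim t^{-3/2}.$$
With (2.4), this proves Theorem 1(c).

By (2.7) and (6.7), $E_j\lesssim t^{-c}\omega_j(1+\max_i\Omega_i/\omega_i)$. Also $b_j/(\omega_j\lambda_j)\to\alpha_j$ for $j\ge2$, and $\Omega_1\lesssim D\lesssim t^{-1-c}$. By (2.6), we conclude that
$$x\to0,\qquad t(D+N)\to0,\qquad\Omega_j/\omega_j\to\alpha_j\quad(j\ge2). \tag{6.8}$$
This proves the converse part of Theorem 2.

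### 6.5. Uniform bounds for tame solutions

Let $u$ be tame on $[T,T_1]$, with $T$ large. Assume one of the following:

* $u$ is a pure $J$-bubble and $T_1=\infty$;
* $u$ is as in case (B), and $\mathcal E(u)-J\mathcal E(Q)\lesssim T_1^{-2-c}$.

Tameness gives $K+DN^3\lesssim t^{-4}$. By (2.1), Proposition 5.1, (2.7), (6.6) and (6.7),
$$D\lesssim t^{-1-c},\quad N\lesssim t^{-3/2},\quad E_j\lesssim t^{-c}\omega_j,\quad\int_t^{T_1}\Xi^2\lesssim t^{-3},\quad\|(g,g_t)\|_{\mathcal S}\lesssim T^{-1}, \tag{6.9}$$
where $\Xi$ is taken with $L=\infty$. The constants do not depend on $u$, $T$, $T_1$ or small $\delta$.

## 7. Uniqueness

Let $u,\tilde u$ be pure $J$-bubbles, tame on $[T,\infty)$, with $\lambda(T)=\tilde\lambda(T)$. Write $[a]=a-\tilde a$. Use the admissible family $\{\lambda_j,\tilde\lambda_j\}$, and put
$$\mathcal X=\|([g],[g_t])\|_{\mathcal S([T,\infty))},\qquad\mathcal Y=\sup_{t\ge T}\sum_j\big(\omega_j|[\lambda_j]|+|[\lambda_j']|+|[b_j]|\big).$$
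Both are finite, and $|[\lambda_j]|\lesssim t\mathcal Y$.

For $k=2$, the scales $\lambda_j$ and $\tilde\lambda_j$ need not be comparable. Call $j$ *close* at time $t$ if $\frac12\le\lambda_j/\tilde\lambda_j\le2$, and *far* otherwise. If $j$ is far, then $\lambda_j+\tilde\lambda_j\lesssim|[\lambda_j]|$.

Let $\bar\Xi=\Xi+\tilde\Xi+t^{-2}$. By (6.9), $\int_T^\infty t^2\bar\Xi^2\lesssim1/T$. Differentiate $z_j(g)=0$ twice, insert $g_{tt}=u_{tt}+\sum(\lambda_i'Y_i)_t$, and use (2.2) with $s=\frac12$. For both solutions we get the first bound below; the second follows from tameness:
$$\lambda_j^{-1/2}|\lambda_j''|+\lambda_j^{-3/2}|\lambda_j'|^2\lesssim\bar\Xi,\qquad\lambda_j^{-1/2}|\lambda_j'|\lesssim1/t. \tag{7.1}$$

**Step 1: $\mathcal X\lesssim T^{-1/2}\mathcal Y$.** With a small potential $V$,
$$(\partial_t^2+\mathcal L+V)[g]=\sum[\lambda_j''Y_j+\lambda_j'\partial_tY_j]-r^{-2}\big(\mathcal N(\lambda,\tilde g)-\mathcal N(\tilde\lambda,\tilde g)\big).$$
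We claim that, modulo the span of the $Y_j$, the right side has $*$-norm $O(t\bar\Xi\mathcal Y)$.

For the sum, this follows from (3.1) and (7.1). If $j$ is close, discard $[\lambda_j'']Y_j$ and use the mean value theorem. If $j$ is far, estimate each term separately.

In the last term, change one scale $\lambda_l$ at a time. If $l$ is close, use $|\lambda_l\partial_{\lambda_l}\mathcal N|\lesssim R_l+S_l|\tilde g|$. If $l$ is far, compare both configurations with the one in which the $l$-th bubble is deleted. With $a=\sum_{i\ne l}\iota_iQ_i+\tilde g$, each difference is
$$f(a+\iota_lQ_l)-f(a)-f(\iota_lQ_l)=O(R_l+S_l|\tilde g|).$$
In either case, (3.1), (6.6) and $S_l/\lambda_l\lesssim w$ bound the $*$-norm by $C|[\lambda_l]|\bar\Xi$. This proves the claim.

The defects of $[g]$ satisfy
$$\mathfrak d_j\lesssim|[\lambda_j]|(N+\tilde N)+t^{-1}(\mathcal X+\mathcal Y),$$
$$\lambda_j^{-1/2}\mathfrak d_j\lesssim|[\lambda_j]|\bar\Xi+\mathcal Y\,\mathfrak m(g)+t^{-1}\mathfrak m([g]).$$
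For far $j$, these follow by estimating $z_j(\tilde g)$, $z_j(g_t)$ and $z_j(\tilde g_t)$ separately. For close $j$, they follow from (2.3), which gives
$$z_j([g])=(\tilde z_j-z_j)(\tilde g),\qquad\lambda_jz_j([g_t])=[\lambda_j'z_j^1(g)]-(\lambda_jz_j-\tilde\lambda_j\tilde z_j)(\tilde g_t).$$
Since $([g],[g_t])\to0$ in $\mathcal H$, Corollary 3.3 with $t_1\to\infty$ completes Step 1.

**Step 2: differences of the modulation equations.** We first show that
$$|[A_j]|+|[A_j^1]|\lesssim T^{-c}\mathcal Y. \tag{7.2}$$
The two proofs are identical, so consider $A_j$. The term $\langle[g_t],Y_j\rangle$ is $O(\mathcal X)$.

By (2.7), the derivative of $\langle\tilde g_t,Y_j\rangle$ with respect to the scale, at scale $s$, is $O(\tilde N(1+|\log s|)^{1/2}+\tilde D)$. The mean of $(1+|\log s|)^{1/2}$ between $\lambda_j$ and $\tilde\lambda_j$ is $O((1+|\log\lambda_j|)^{1/2})$. By (6.7), $|\langle\tilde g_t,[Y_j]\rangle|\lesssim t^{-c}\omega_j|[\lambda_j]|$.

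For the cross terms $[\lambda_i'\langle Y_i,Y_j\rangle]$, let $p=\min(i,j)$ and $q=\max(i,j)$. Then $|\lambda_i'|\lesssim\lambda_p\omega_p$. Change $\lambda_q$ first, then $\lambda_p$, then $\lambda_i'$. The three changes are bounded by constant multiples of
$$\nu_{pq}^{k-2}\frac{\omega_p}{\omega_q}\mathcal Y,\qquad\lambda_p\sup_{\rm mixed}\frac{\lambda_q^{k-1}}{\lambda_p^k}\,\mathcal Y,\qquad\tilde\nu_{pq}^{k-1}\mathcal Y .$$
Each is $O(t^{-c}\mathcal Y)$ by §6.4. This proves (7.2).

In $\mathcal F_j$, change $\lambda_j$ first, then the other scales, then $g$. Lemma 2.1 and (6.6) give
$$[\mathcal F_j]=\kappa_j\big(1+O(\delta+t^{-1})\big)\omega_j^2[\lambda_j]+O\Big(t^{-1-c}\mathcal Y+t^{-2}\mathcal X+(\mathfrak m(g)+\mathfrak m(\tilde g))\,\mathfrak m([g])\Big).$$
Here $\kappa_1=0$. For $j\ge2$, $\kappa_j=(k-1)\alpha_j(\alpha_j+1)$ if $k\ge3$, and $\kappa_j=\gamma$ if $k=2$. The last error has $L^1(dt)$ norm $O(T^{-c}\mathcal Y)$.

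Finally,
$$|[\lambda_j'A_j^1/\lambda_j]|\lesssim\Omega_j|[A_j^1]|+\tilde E_j\big(|[\lambda_j']|+\Omega_j|[\lambda_j]|\big).$$
For $j=1$ this is $O(t^{-1-c}\mathcal Y)$. For $j\ge2$ it is $O((T^{-c}\omega_j+\tilde e_j)\mathcal Y)$, by (6.7). The first bound in (2.7), with (6.9) and Hölder's inequality on dyadic intervals, gives $\int_T^\infty\tilde e_j\lesssim T^{-c}$.

**Step 3: hyperbolicity.** For $j=1$, integrate $[b_1]'$ from infinity and $[\lambda_1]'$ from $T$. The contribution of $j=1$ to $\mathcal Y$ is then $O(T^{-c}\mathcal Y)$.

For $j\ge2$, let $\tau=\int_T^t\omega_j$ and $v=(\omega_j[\lambda_j],[b_j])$. Put $\beta=1$ if $k\ge3$ and $\beta=0$ if $k=2$, so that $\omega_j'/\omega_j^2=-\beta+O(1/t)$. Then
$$\frac{dv}{d\tau}=\begin{pmatrix}-\beta&-1\\-\kappa_j&0\end{pmatrix}v+\mathrm{err},\qquad\|\mathrm{err}\|_{L^\infty(d\tau)+L^1(d\tau)}\lesssim(\delta+T^{-c})\mathcal Y .$$
The matrix has negative determinant, and its eigenvectors have nonzero first component.

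Since $v$ is bounded, its unstable component is given by Duhamel's formula from infinity. The condition $[\lambda_j](T)=0$ then controls its stable component at $\tau=0$. Hence $\sup|v|\lesssim(\delta+T^{-c})\mathcal Y$.

With (2.6) and (7.2), we obtain $\mathcal Y\lesssim(\delta+T^{-c})\mathcal Y$. Fix $\delta$ small and then $T_*$ large. Then $\mathcal Y=\mathcal X=0$, so $u=\tilde u$. ∎

## 8. Existence

Choose $0<\delta_1\ll\delta_2\ll\dots\ll\delta_J\ll\delta$, put $\delta'=\delta_1/4$, and enlarge $T_*$ accordingly. For $j\ge2$ and $k\ge3$, let $a_j>0$ solve
$$a_j(a_j+2\alpha_j+1)=(k-2)\alpha_j(\alpha_j+1).$$
For $k=2$ let $a_j=0$.

Fix $T_1>T$. Take $x^1$ in the box $|x_1^1|\le\delta_1/2$, $|x_j^1|\le\delta_j$ $(j\ge2)$, and let $\lambda$ be determined by $x(T_1,\lambda)=x^1$. With alternating signs, solve (1.1) backward from
$$u(T_1)=\mathcal Q(\lambda),\qquad u_t(T_1)=\sum_{j\ge2}(\alpha_j+a_jx_j^1)\,\omega_j\lambda_jY_j .$$
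These data are smooth. They satisfy $g=g_t=0$ by (2.3), and $\mathcal E(u)-J\mathcal E(Q)\lesssim\sum\nu_j^k\lesssim T_1^{-2-c}$. So (6.9) holds as long as the solution stays tame.

Suppose also that $|x_j|\le\delta_j$ for all $j$ on the interval considered. For $j\ge2$ put $q_j=b_j/(\omega_j\lambda_j)$. By (2.6), Lemma 2.1 and (6.9),
$$\frac{\lambda_j'}{\lambda_j}=-\omega_j\big(q_j+O(t^{-c})\big),\qquad q_j'=\omega_j\Big(q_j^2+\beta q_j-\gamma\frac{\theta_j^2}{\omega_j^2}+O(t^{-c})\Big). \tag{8.1}$$
Let $\hat q_j=q_j-\alpha_j-a_jx_j$. Then $\hat q_j(T_1)=O(T_1^{-c})$.

For $k\ge3$ we have $\gamma t^2\theta_j^2=\alpha_j(\alpha_j+1)e^{(k-2)x_j-kx_{j-1}}$. Thus
$$tx_j'=-a_jx_j-\hat q_j+O(t^{-c}),$$
$$t\hat q_j'=(2\alpha_j+1+a_j)\hat q_j+O(|x_{j-1}|+x_j^2+\hat q_j^2+t^{-c}).$$
The second equation is stable backward in time, so $|\hat q_j|\lesssim\delta_{j-1}+\delta_j^2+T^{-c}$.

For $k=2$ we have $\hat q_j'=\omega_j(2\sqrt\gamma\,\hat q_j+O(\hat q_j^2+t^{-c}))$, so $|\hat q_j|\lesssim T^{-c}$. Hence $(\log\nu_j)'=-\omega_j(\sqrt\gamma+O(T^{-c}))$. Now differentiate the definition of $x_j$, using $\omega_2=e^{-x_1}$ and, for $j\ge3$, $\nu_{j-1}\omega_j=\omega_{j-1}$.

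In both cases the result is
$$x_1'=O(t^{-1-c}),\qquad x_j'=-\Gamma_j\big(x_j+O(\delta_{j-1}+\delta_j^2+T^{-c})\big)\quad(j\ge2), \tag{8.2}$$
with $\Gamma_j>0$. Explicitly, $\Gamma_j=a_j/t$ for $k\ge3$. For $k=2$, $\Gamma_2=1/t$ and $\Gamma_j=\sqrt\gamma\,\omega_{j-1}$ for $j\ge3$.

These estimates strictly improve the tameness bounds on $D+N$ and $\Omega_j$, and they keep $|x_1|<\delta_1$. The solution cannot blow up meanwhile, since its scales are bounded below and $g$ is small. So it continues backward until it reaches $T$, or until $|x_j|=\delta_j$ for some $j\ge2$.

By (8.2), such an exit is transversal. Therefore the stopping time, and the value $\Phi(x^1)$ of $x$ at that time, are continuous in $x^1$.

On the faces $x_j^1=\pm\delta_j$ with $j\ge2$, we have $\Phi_j=\pm\delta_j$. On the faces $x_1^1=\pm\delta_1/2$, we have $\pm\Phi_1>\delta'$. By the Poincaré–Miranda theorem, some $x^1$ satisfies $\Phi(x^1)=x(T,\lambda^0)$. This point lies on no exit face, so the stopping time is $T$. We have found a solution that is tame on $[T,T_1]$ and has $\lambda(T)=\lambda^0$.

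Let $T_1\to\infty$. On compact time intervals, the scales are uniformly Lipschitz and bounded below. By Proposition 5.1(B), $(u_t,u_{tt})$ is bounded in $\mathcal H$ and $g/r^2$ is bounded in $L^2$. A subsequence converges locally uniformly, and weakly in these spaces.

The limit solves (1.1) and is locally Lipschitz in time with values in the energy space. Its nonlinear term $r^{-2}\mathcal N$ lies in $L^\infty_{\rm loc}L^2$, so it is a strong solution. The conditions $z_j(g)=0$ and $\lambda(T)=\lambda^0$ pass to the limit. So does tameness, by lower semicontinuity. In particular $D\le1/t$, so the limit is a pure $J$-bubble. Theorem 2 is proved. ∎

## 9. Proof of Corollary 3

Existence follows from Theorem 2. Let $u,\tilde u$ be normalized pure two-bubbles. For large $T$, choose $\tilde T$ with $\tilde\nu_2(\tilde T)=\nu_2(T)$, and put $m=\lambda_1(T)/\tilde\lambda_1(\tilde T)$. By Theorem 1(b), $\tilde T/T\to1$ and $m\to1$ as $T\to\infty$.

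The solution
$$\hat u(t,r)=\tilde u\big(\tilde T+(t-T)/m,\;r/m\big)$$
has the same scales as $u$ at time $T$. The ratio $(\tilde T+(t-T)/m)/t$ tends to $1$ uniformly for $t\ge T$. By (6.8), both $u$ and $\hat u$ are tame on $[T,\infty)$ when $T$ is large. Section 7 gives $u=\hat u$.

By the theorem of [JL1] quoted in §1, this solution is global, and the statement about threshold solutions follows. Theorem 1(a) applies with every $T_0$, so the solution is smooth everywhere.

Finally let $k=2$. Then $K$, $D$ and $\mu$ are $O(e^{-ct})$. By Proposition 5.1 and (2.7), so are $N$ and $E_2$. Hence $\lambda_1-1$ and the errors in (8.1) are $O(e^{-ct})$. Since $\hat q_2\to0$, integrating its equation from infinity gives $\hat q_2=O(e^{-ct})$. Therefore $(\log\lambda_2)'=-4/\sqrt\pi+O(e^{-ct})$, and a time translation gives the stated formula. ∎
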